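\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cov}{cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}

\title{Almost Tight Approximation Bounds for Unsplittable Flow\\ on Paths with Bags or Time Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unsplittable flow problem on a path asks for a most profitable set of tasks, each with a fixed subpath and a demand, that respects the edge capacities. It has two standard scheduling generalizations. In the first, a job may be placed anywhere in a time window. In the second, which contains the first, the $n$ tasks come in bags and at most one task per bag may be chosen. It has been open whether these problems admit a constant factor approximation. The best known ratio was $O(\log n/\log\log n)$.

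We give a randomized polynomial time $O(\sqrt{\log\log n})$-approximation algorithm for both problems.

We also show that neither problem admits a constant factor approximation unless $P=NP$, and that the ratio $\Omega(\sqrt{\log\log n/\log\log\log n})$ is unavoidable unless $NP$ has quasi-polynomial time algorithms. The lower bounds hold even if every time window is the whole path and all numbers are written in unary. Thus the approximation threshold of both problems is $(\log\log n)^{1/2\pm o(1)}$.
\end{abstract}

\section{Introduction}

An instance of the Unsplittable Flow Problem on a Path (UFPP) consists of a path whose edges $e$ have capacities $u_e$, and of $n$ tasks. Task $j$ has a subpath $P_j$, a \emph{demand} $d_j$ and a \emph{profit} $w_j$. One looks for a set of tasks of maximum profit whose total demand on each edge is within the capacity. In \emph{bagUFP}, the tasks are in addition partitioned into \emph{bags}, and a solution may contain at most one task of each bag.

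Bags arise when the path is read as a time axis and the capacity as the available amount of a resource. A bag is then a job, and its tasks are the ways of executing it. The main example is \emph{UFPP with time windows (twUFP)}. Here a job has a demand, a profit, a length and a window, and its bag has one task for each subpath of that length inside the window. The special case in which every window is the whole path is called \emph{spanUFP}.

UFPP itself is well understood. Bonsma, Schulz and Wiese~\cite{BSW} found the first constant factor approximation. The ratio was lowered to $2+\epsilon$ in~\cite{AGLW}, and after further improvements Grandoni, M\"omke and Wiese~\cite{GMW} obtained a polynomial time approximation scheme. With bags or time windows, constant ratios are known if all capacities are equal~\cite{BBFNS,PUW}, if no demand exceeds the smallest capacity~\cite{CCGRS}, or if all profits are equal~\cite{GIU}.

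The general case has resisted. The paper~\cite{BSW} closes by asking which generalizations of UFPP, such as those from scheduling, still admit a constant ratio. Chakaravarthy et al.~\cite{CCGRS} gave an $O(\log n)$-approximation for bagUFP, and Grandoni, Ingala and Uniyal~\cite{GIU} improved this to $O(\log n/\log\log n)$. No better ratio was known even for twUFP. The only lower bound was APX-hardness, due to Spieksma~\cite{Spi} for bags and to Armbruster et al.~\cite{AGHTW} for spanUFP. The latter authors also showed that if capacities may be exceeded by a factor $1+\epsilon$, then in quasi-polynomial time one can achieve the ratio $2+\epsilon$ for twUFP and $1+\epsilon$ for spanUFP. They left as an open problem to obtain a constant ratio for twUFP without exceeding the capacities, even in quasi-polynomial time.

\subsection{Our Contribution and Outline}

We answer this question in the negative, and we determine the best possible ratio up to a factor $O(\sqrt{\log\log\log n})$.

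\begin{theorem}\label{thm:alg}
There is a randomized polynomial time $O(\sqrt{\log\log n})$-approximation algorithm for bagUFP, and hence for twUFP.
\end{theorem}

\begin{theorem}\label{thm:hard}
The following holds for spanUFP with all numbers written in unary, and hence for twUFP and bagUFP.
\begin{itemize}
\item[(i)] Approximating the problem within any constant factor is NP-hard.
\item[(ii)] There is a constant $c>0$ such that no quasi-polynomial time algorithm has ratio at most $c\sqrt{\log\log n/\log\log\log n}$, unless $NP\subseteq \mathrm{DTIME}(2^{\mathrm{polylog}\,N})$.
\end{itemize}
\end{theorem}

Our reduction is a deterministic gap reduction. It therefore also excludes randomized algorithms, under the randomized versions of the two assumptions.

The algorithm separates small from large tasks. Small tasks are easy (Section~\ref{sec:small}). For large tasks we start from the representation by rectangles of~\cite{BSW}. In Section~\ref{sec:large} we use an optimal dual solution of a linear program to stretch the path, so that no task has more profit than length. After that, rectangles can be aligned with a hierarchical grid at almost no cost. What remains is a packing problem in a tree of height $D=O(\log n)$.

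The core of the algorithm is an $O(\sqrt{\log D})$-approximation for this problem (Section~\ref{sec:tree}). The difficulty is that rounding has to be correlated, and then tends to pick several tasks of one bag together. We measure by a number $h$ how widely the fractional solution spreads a bag over the branches of the tree. If $h$ is small, a modification of the fractional solution can be rounded with a loss of about $h$. If $h$ is large, we move the tasks into a second fractional solution, in which the spread works in our favor. This loses about $(\log D)/h$. The two losses meet at $h=\sqrt{\log D}$. The parts are put together in Section~\ref{sec:main}.

In Section~\ref{sec:hard} we show that this trade-off is inherent. We overlay $H$ classes of jobs, each of which encodes a covering problem with $H$ stages, on $H^2$ different scales. For a satisfiable formula, half of every class can be scheduled at once. Otherwise, every solution is worth only a constant number of classes. Section~\ref{sec:discussion} lists some open questions.

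\subsection{Related Results}

With unit demands and capacities, twUFP is the non-preemptive throughput maximization problem, which has a $(2+\epsilon)$-approximation~\cite{BBFNS}. For unit profits there has been much recent progress~\cite{AGTW,CKKMOS}. Bags can also be expressed by a monotone submodular objective. For UFPP with such an objective, Adamaszek et al.~\cite{ACEW} gave an $O(\log n)$-approximation. Theorem~\ref{thm:hard} rules out a constant ratio there as well (Corollary~\ref{cor:sub}).

We borrow several techniques. The distinction between corner intersections and crossings of rectangles, and the rounding used for the former, are from the literature on independent sets of rectangles~\cite{CH,LNO}. They were applied to bagUFP in~\cite{GIU}. Shifted hierarchical grids are standard, see~\cite{EJS}. Our linear program for trees and its top-down rounding follow the group Steiner tree algorithm of Garg, Konjevod and Ravi~\cite{GKR}. Used directly, that method loses a factor of order $D$; the two transformations that reduce the loss to $\sqrt{\log D}$ are new. In the hardness proof, Lemma~\ref{lem:sets} is a version of Feige's construction for maximum coverage~\cite{Fei}. Lemma~\ref{lem:tables} adapts the critical branching process behind the lower bounds for group Steiner trees~\cite{HKKSW,HK}. We prove both in the form we need.

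\section{Preliminaries}\label{sec:prelim}

Capacities, demands and profits are positive integers. We write $B(j)$ for the bag of task $j$, and $x(S)=\sum_{j\in S}x_j$ for a vector $x$. The ratio of a randomized algorithm refers to its expected profit. When designing algorithms we assume that $n$ exceeds a suitable constant. We also assume that the path has $m=O(n)$ edges, since adjacent edges used by the same tasks can be merged. If the tasks are split into $k$ parts, then one part holds a $1/k$ fraction of the optimum. So we may treat the parts separately, at a loss of a factor $k$.

The \emph{bottleneck capacity} $b(j)$ is the smallest capacity on $P_j$, and $\ell(j)=b(j)-d_j$. Tasks with $\ell(j)<0$ are deleted. A task is \emph{small} if $d_j\le b(j)/8$, and \emph{large} otherwise.

We draw the path on the real line, with arbitrary positive edge lengths, and regard $P_j$ as an open interval $(s_j,t_j)$. The length of an interval $I$ is $|I|$. The \emph{rectangle} of $j$ is $P_j\times(\ell(j),b(j))$. Two tasks \emph{conflict} if their rectangles intersect. This does not depend on the edge lengths.

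\begin{theorem}[{\cite[Section 4]{BSW}}]\label{thm:BSW}
A set of tasks without conflicts respects all capacities. A set of large tasks that respects all capacities can be partitioned into $16$ sets without conflicts.
\end{theorem}

We call a set \emph{admissible} if it has no conflicts and at most one task of each bag. The largest profit of an admissible subset of $A$ is denoted by $\opt(A)$.

Conflicts can be described by intervals alone. Let $z_j$ be the midpoint of a fixed edge of $P_j$ with capacity $b(j)$. Let $K_j$ be the largest open interval containing $P_j$ in which all edges have capacity greater than $\ell(j)$. The point $z_j$ cuts $K_j$ into the left and the right \emph{leg} of $j$. We count $z_j$ as part of both legs.

\begin{proposition}\label{prop:conflict}
If $z_i\in K_j$, then $P_i\subseteq K_j$. Tasks $i$ and $j$ conflict if and only if $P_i\cap P_j\neq\emptyset$, $z_i\in K_j$ and $z_j\in K_i$.
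\end{proposition}
\begin{proof}
If $P_i$ meets $K_j$, then the statements $b(i)>\ell(j)$, $P_i\subseteq K_j$ and $z_i\in K_j$ are equivalent. A conflict means that $P_i$ meets $P_j$, $b(i)>\ell(j)$ and $b(j)>\ell(i)$.
\end{proof}

\section{Small Tasks}\label{sec:small}

A constant ratio for small tasks is known~\cite{CCGRS}. We include a short proof.

\begin{theorem}\label{thm:small}
There is a randomized polynomial time $O(1)$-approximation algorithm for bagUFP with only small tasks.
\end{theorem}
\begin{proof}
Let $x$ be an optimal solution of the linear relaxation with the capacity constraints and the constraints $x(B)\le1$ for all bags $B$. Task $j$ has \emph{class} $k$ if $2^k\le b(j)<2^{k+1}$. Then $d_j<2^{k-2}$. A task of class $k$ on an edge $e$ uses the nearest edge of capacity below $2^{k+1}$ to the left or to the right of $e$ (possibly $e$ itself). So the fractional demand of class $k$ on $e$ is at most $2^{k+2}$.

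Draw every task $j$ independently with probability $x_j/64$. Keep a drawn task $j$ of class $k$ if no other task of its bag is drawn, and if the other drawn tasks of class $k$ put a demand of at most $2^{k-2}$ on the first edge of $P_j$. By Markov's inequality, a drawn task is kept with probability at least $1-\frac1{64}-\frac14$.

The kept tasks of class $k$ on an edge $e$ all use the first edge of the one that starts last. Their total demand is therefore at most $2^{k-1}$. Summing over all $k$ with $2^k\le u_e$ gives at most $u_e$.
\end{proof}

\section{Large Tasks}\label{sec:large}

By Theorem~\ref{thm:BSW}, large tasks are handled by the following result.

\begin{theorem}\label{thm:large}
There is a randomized polynomial time $O(\sqrt{\log\log n})$-approximation algorithm for finding an admissible set of maximum profit.
\end{theorem}

We will reduce this to a problem on trees.

\begin{definition}
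A \emph{tree instance} consists of a rooted tree, in which the children of each node are linearly ordered, and of tasks with profits that are partitioned into bags. Task $j$ has a \emph{stem} $Q_j$, which is the set of nodes on the path from a node $a_j$ down to a node $v_j$ (possibly $a_j=v_j$). It also has a \emph{base} $I_j$, which is a non-empty set of consecutive children of $v_j$. Two tasks \emph{clash} if the base of one meets the base or the stem of the other. A \emph{solution} is a set without clashes that has at most one task of each bag.
\end{definition}

\begin{theorem}\label{thm:tree}
There is a randomized polynomial time $O(\sqrt{\log D})$-approximation algorithm for tree instances with at most $D$ nodes on every root-leaf path.
\end{theorem}

Theorem~\ref{thm:tree} is proved in Section~\ref{sec:tree}. In this section we derive Theorem~\ref{thm:large} from it.

\subsection{Light Sets of Tasks}

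We begin with sets for which independent rounding works.

\begin{definition}
A graph on a set $A$ of tasks is \emph{$\alpha$-light} if each task is assigned at most $\alpha$ cliques, such that of any two adjacent tasks, one lies in a clique assigned to the other. The set $A$ is \emph{$\alpha$-light} if its conflict graph is.
\end{definition}

For an $\alpha$-light graph with $\alpha\ge1$, consider the linear program
\begin{equation}\label{eq:lightLP}
\max\Big\{\sum_{j\in A}w_jx_j:\ x\ge0,\ \ x(B)\le 1\text{ for all bags }B,\ \ x(C)\le \tfrac1\alpha\text{ for all assigned cliques }C\Big\}.
\end{equation}

\begin{lemma}\label{lem:light}
Let $V$ be the value of \eqref{eq:lightLP}. In polynomial time we can find a random independent set with at most one task per bag and with expected profit at least $V/8$. This is an $8\alpha$-approximation of the best such set.
\end{lemma}
\begin{proof}
Draw each task $j$ independently with probability $x_j/4$, where $x$ is optimal. Discard $j$ if another drawn task lies in $B(j)$ or in a clique assigned to $j$. This happens with probability at most $\frac14+\frac14$, which gives the first claim. For the second, note that $1/\alpha$ times the incidence vector of the best set is feasible.
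\end{proof}

\begin{lemma}\label{lem:classes}
Let $N\ge 2$ be an integer, and suppose that the lengths $|P_j|$, $j\in A$, differ by factors less than $2^N$. In polynomial time we can partition $A$
\begin{itemize}
\item[(i)] into two sets that are $(4+8N)$-light, and
\item[(ii)] into $O(\log N)$ sets that are $12$-light.
\end{itemize}
\end{lemma}
\begin{proof}
Every rectangle is composed of tiles of the form edge $\times$ unit interval. Assign to each task four cliques, namely the tasks whose rectangles contain a given corner tile of its rectangle. If two intersecting rectangles contain no corner tile of each other, then each lies inside the other in one coordinate. So it remains to cover the pairs in which $i$ \emph{spans} $j$, meaning that $P_j\subseteq P_i$ and $(\ell(i),b(i))\subseteq(\ell(j),b(j))$. For such a pair,
\begin{equation}\label{eq:span}
P_j\subseteq P_i\subseteq K_i\subseteq K_j .
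\end{equation}

Scale the lengths so that $2\le|P_j|<2^{N+1}$. The \emph{margin} $\sigma_j$ is the distance from $P_j$ to the complement of $K_j$. Let $f_j=\lfloor\log_2|P_j|\rfloor$, and let $g_j$ be $\lfloor\log_2\sigma_j\rfloor$ clipped to $\{1,\dots,N+1\}$ (with $g_j=1$ if $\sigma_j=0$). The \emph{range} of $j$ consists of $f_j$, $g_j$ and the integers between them. Call $j$ \emph{tall} if $f_j<g_j$, and \emph{flat} otherwise. If $h$ is in the range of $j$, then
\[
|P_j|<2^{h+1},\ \sigma_j\ge 2^h\ \text{ if $j$ is tall},\qquad |P_j|\ge2^{h},\ \sigma_j<2^{h+1}\ \text{ if $j$ is flat}.
\]
Suppose that we have picked a number $h_j$ in the range of each task $j$. For every $h$, the following two statements hold.

\emph{The tall tasks $i$ with $h_i=h$ that span a given task $j$ are covered by four cliques.} Their intervals $P_i$ all contain $z_j$, so $|z_i-z_j|<2^{h+1}$. Hence they fall into four groups, within which the points $z_i$ are less than $2^h$ apart. As their margins are at least $2^h$, each group is a clique by Proposition~\ref{prop:conflict}.

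\emph{The flat tasks $j$ with $h_j=h$ that are spanned by a given task $i$ are covered by eight cliques.} By \eqref{eq:span}, $s_j-s_i$ or $t_i-t_j$ lies in $[0,2^{h+1})$. So $P_j$ contains one of the points $s_i+c2^{h-1}$ and $t_i-c2^{h-1}$ with $c\in\{1,2,3,4\}$. Tasks that contain the same point conflict, since their rectangles all cover the heights $(\ell(i),b(i))$.

For (i), let $h_j=f_j$ and separate the tall from the flat tasks. For (ii), let $h_j$ be the unique number in the range of $j$ that is divisible by the highest power of two. Partition the tall tasks and the flat tasks according to this power. If $i$ spans $j$, then $f_j\le f_i$ and $g_i\le g_j$ by \eqref{eq:span}. If moreover both lie in the same part, then their ranges are nested, and hence $h_i=h_j$. So each task needs the cliques for only one value of $h$.
\end{proof}

With unit edge lengths, these two lemmas already give the ratio $O(\log\log n)$.

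\subsection{Stretching the Path}\label{ssec:stretch}

We now choose edge lengths that reflect the profits.

\begin{lemma}\label{lem:stretch}
Let $A\ne\emptyset$ be $\alpha$-light, and let $V$ be the value of \eqref{eq:lightLP}. In polynomial time we can find a set $A'\subseteq A$ with $\opt(A')\ge\opt(A)-2V$, and edge lengths such that
\begin{itemize}
\item every edge has length at least $V/m$, and the path has length $W\le13\alpha V$, and
\item for every $j\in A'$, the interval $P_j$ and both legs of $j$ have length at least $w_j$.
\end{itemize}
\end{lemma}
\begin{proof}
An optimal dual solution consists of numbers $p_B,\nu_C\ge0$ with $\sum_Bp_B+\frac1\alpha\sum_C\nu_C=V$ and $p_{B(j)}+\sum_{C\ni j}\nu_C\ge w_j$ for all $j$. Let $A'=\{j\in A: w_j>2p_{B(j)}\}$. An admissible set has profit at most $2V$ outside $A'$. For $j\in A'$ we have $2\sum_{C\ni j}\nu_C\ge w_j$.

Start with length $V/m$ on every edge. For each non-empty assigned clique $C$, add $4\nu_C$ to the length of three edges: an edge common to all $P_i$ with $i\in C$, and the first and the last edge of $K_C=\bigcap_{i\in C}K_i$. The total length is at most $V+12\alpha V$. If $j\in C$, then $P_j\subseteq K_C\subseteq K_j$ by Proposition~\ref{prop:conflict}. So $P_j$ and each leg of $j$ contain at least half of one of the three edges, and gain at least $2\nu_C$ in length.
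\end{proof}

Until the end of this section, $A$ is an $O(\log n)$-light set, and $A'$ and the lengths come from Lemma~\ref{lem:stretch}. The path is the interval $[0,W]$. Lemma~\ref{lem:light} gives $V\le8\opt(A)$, and so
\begin{equation}\label{eq:W}
W=O(\log n)\cdot\opt(A).
\end{equation}

For $j\in A'$, let $L_j$ be the shorter leg. The \emph{foot} $F_j$ is the shorter of the intervals $P_j$ and $L_j$, and the \emph{reach} $\tau_j$ is the length of the longer one. Ties are broken arbitrarily. Note that $z_j\in F_j$ and $w_j\le|F_j|$. Split $A'$ into four parts, according to whether $L_j$ is the left or the right leg, and whether $F_j$ is $P_j$ or $L_j$. From now on \emph{all tasks belong to one of these parts}. By symmetry we assume that $L_j$ is the left leg.

\begin{lemma}\label{lem:feet}
Let $i$ and $j$ be two tasks.
\begin{itemize}
\item[(i)] If they conflict, then $F_i$ meets $F_j$, and all of $F_j$ is within distance $2\tau_j$ of $s_i$.
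\item[(ii)] If $F_i$ meets $F_j$ and $|F_i|+|F_j|<\min\{\tau_i,\tau_j\}$, then they conflict.
\end{itemize}
\end{lemma}
\begin{proof}
We use Proposition~\ref{prop:conflict} throughout.

(i) The intervals $P_i$ and $P_j$ intersect, and the smaller of $z_i$ and $z_j$ lies in $L_i\cap L_j$. So the feet intersect. Since $P_i$ lies in $K_j$ and meets $P_j$, the point $s_i$ lies in the closure of $L_j\cup P_j$. This interval contains $F_j$ and has length at most $2\tau_j$.

(ii) Suppose that the feet are $P_i$ and $P_j$. Then $|z_i-z_j|\le|F_i|+|F_j|$, which is less than the length of any leg of $i$ or $j$. Hence $z_i\in K_j$ and $z_j\in K_i$. Now suppose that the feet are $L_i$ and $L_j$, and say $z_i\le z_j$. Since the feet intersect, $z_i\in L_j\subseteq K_j$. If $z_j\notin P_i$, then $P_i\subseteq L_i\cup L_j$, which contradicts $|P_i|=\tau_i>|F_i|+|F_j|$. So $z_j\in P_i\cap P_j$, and in particular $z_j\in K_i$.
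\end{proof}

Let $\Gamma=\lceil\log_2n\rceil^4$. A length has \emph{level} $k$ if it lies in $(W\Gamma^{-k-1},W\Gamma^{-k}]$. Let $\varphi_j$ be the level of $|F_j|$, also called the level of $j$, and let $\psi_j$ be the level of $\tau_j$. Then $0\le\psi_j\le\varphi_j$. All feet have length at least $V/(2m)\ge W/n^{O(1)}$.

A task $j$ of a set $S$ is \emph{marginal in $S$} if for some $i\in S$, all of $F_j$ lies within distance $|F_i|/\Gamma$ of one of three points: the two endpoints of $F_i$, and $s_i$. By Lemma~\ref{lem:feet}(i),
\begin{equation}\label{eq:far}
\text{if $i,j\in S$ conflict and $\psi_j\ge\varphi_i+3$, then $j$ is marginal in $S$,}
\end{equation}
because then $\tau_j<|F_i|/\Gamma^2$. The purpose of stretching the path is that marginal tasks can now be ignored.

\begin{lemma}\label{lem:marginal}
If no two tasks of $S$ with equal level conflict, then the marginal tasks of $S$ have total profit $O(\opt(A)/\log n)$.
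\end{lemma}
\begin{proof}
We first show that every point $y$ lies in the feet of at most $q=O(\log n)$ tasks of $S$. Consider those tasks of $S$ whose feet contain $y$, have a given level, and have length in $[2^k,2^{k+1})$ for a given integer $k$. Their points $z_j$ are covered by eight closed intervals of length $2^{k-1}$. As $|P_j|\ge2^k$, the interval $P_j$ contains an endpoint of the interval that covers $z_j$. Two tasks with the same interval and the same endpoint conflict, since all their legs have length at least $2^k$. So there are at most $16$ such tasks. Only $O(\log n)$ pairs of a level and a value $k$ occur, which proves the claim.

It follows that $\sum_{i\in S}|F_i|\le qW$. So the feet of the marginal tasks lie in a set of measure at most $6qW/\Gamma$, and their total length is at most $6q^2W/\Gamma$. Now use $w_j\le|F_j|$ and \eqref{eq:W}.
\end{proof}

\subsection{From Rectangles to a Tree}

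Call $j$ \emph{slim} if $\varphi_j\ge\psi_j+3$, and \emph{plump} otherwise.

\begin{lemma}\label{lem:plump}
For a set $X$ of plump tasks, we can find in polynomial time an admissible set of expected profit $\Omega(\opt(X)/\log\log\log n)-O(\opt(A)/\log n)$.
\end{lemma}
\begin{proof}
Losing a factor five, assume that all levels $\varphi_j$ are congruent modulo five. Within a level, the lengths $|P_j|$ differ by factors less than $\Gamma^3$. So Lemma~\ref{lem:classes}(ii) splits each level into $O(\log\log\Gamma)=O(\log\log\log n)$ parts that are $12$-light. For each $k$, take the union of the $k$-th parts of all levels, with the graph of conflicts between tasks of equal level. This graph is $12$-light. Apply Lemma~\ref{lem:light} to it, and let $S$ be the best of the resulting sets.

If $i,j\in S$ conflict, then their levels differ, say $\varphi_j\ge\varphi_i+5$. Then $\psi_j\ge\varphi_i+3$. By \eqref{eq:far}, deleting the marginal tasks makes $S$ admissible. Lemma~\ref{lem:marginal} bounds the loss.
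\end{proof}

\begin{lemma}\label{lem:slim}
For a set $X$ of slim tasks, we can find in polynomial time an admissible set of expected profit $\Omega(\opt(X)/\sqrt{\log\log n})-O(\opt(A)/\log n)$.
\end{lemma}
\begin{proof}
Let $k^*=2+\max_j\varphi_j$, and let $\xi$ be a uniformly random multiple of $W\Gamma^{-k^*}$ in $[0,W)$. For $0\le k\le k^*$, the \emph{cells} of level $k$ are the intervals $[\xi+iW\Gamma^{-k},\xi+(i+1)W\Gamma^{-k})$ with $i\in\mathbb Z$. Choose $c\in\{0,1,2\}$ uniformly. Put each level that is congruent to $c$ modulo three into a set $\mathcal L$, independently with probability $1/2$. \emph{Retain} a task $j\in X$ if
\[
\varphi_j\in\mathcal L,\qquad \mathcal L\cap[\psi_j-2,\psi_j+2]=\emptyset,\qquad\text{and $F_j$ lies in one cell of level $\varphi_j-1$.}
\]
The last condition fails with probability at most $2/\Gamma$. As $j$ is slim, it is retained with probability at least $\frac16\cdot\frac14\cdot\frac12=\frac1{48}$.

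We turn the retained tasks into a tree instance. The nodes are a root and the cells that meet $[0,W]$ and whose level is congruent to $c-1$ modulo three. They are arranged by inclusion, with children ordered from left to right. This tree has polynomial size and height $O(\log n)$. For a retained task $j$, let $v_j$ be the cell of level $\varphi_j-1$ that contains $F_j$. The base $I_j$ consists of the cells of level $\varphi_j+2$ that meet $F_j$. The stem $Q_j$ consists of $v_j$ and its ancestors of level at least $\psi_j$.

\smallskip\noindent\emph{The tree instance has a good solution.}
Take an optimal admissible set $S\subseteq X$. Delete its marginal tasks and the tasks that are not retained. Consider two remaining tasks $i$ and $j$ that clash.

Suppose that $\varphi_i<\varphi_j$. Then some cell lies in $I_i\cap Q_j$, so $\psi_j\le\varphi_i+2$. As $\varphi_i\in\mathcal L$, this forces $\varphi_i\ge\psi_j+3$. Thus $|F_i|+|F_j|\le2W\Gamma^{-\varphi_i}<\min\{\tau_i,\tau_j\}$, and the feet are disjoint by Lemma~\ref{lem:feet}(ii). The common cell contains $F_j$ and meets $F_i$, so its closure contains an endpoint of $F_i$. Its length is less than $|F_i|/\Gamma$. Hence $j$ was marginal, a contradiction.

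So $\varphi_i=\varphi_j$, and the bases intersect. The feet of one level are pairwise disjoint by Lemma~\ref{lem:feet}(ii), and they are longer than the cells of their bases. Hence $F_i$ and $F_j$ are neighbors in the left-to-right order of these feet. In each level, keep the tasks in even or in odd positions, whichever are more profitable. This removes all clashes. By Lemma~\ref{lem:marginal}, the expected optimum of the tree instance is at least $\opt(X)/96-O(\opt(A)/\log n)$.

\smallskip\noindent\emph{Solutions can be transferred back.}
Compute a solution $S'$ with Theorem~\ref{thm:tree}. Suppose that $i,j\in S'$ conflict and $\varphi_i\le\varphi_j$. Their feet intersect by Lemma~\ref{lem:feet}(i), while their bases do not. So the levels differ, and $\varphi_j\ge\varphi_i+3$. Then $F_j$ lies in a cell of level $\varphi_i+2$, which is $v_j$ or an ancestor of $v_j$. This cell meets $F_i$, so it belongs to $I_i$, and therefore not to $Q_j$. This means that $\psi_j\ge\varphi_i+3$. By \eqref{eq:far}, deleting the marginal tasks makes $S'$ admissible. Lemma~\ref{lem:marginal} again bounds the loss.
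\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Apply Lemma~\ref{lem:classes}(i) with unit edge lengths. Losing a factor two, we may assume that the set $A$ of all tasks is $O(\log n)$-light. We compute the solution of Lemma~\ref{lem:light}. We also apply Lemmas~\ref{lem:plump} and~\ref{lem:slim} to the plump and the slim tasks of each of the four parts of $A'$. We return the best of these nine sets.

If $V\ge\opt(A)/4$, then the first set has expected profit at least $\opt(A)/32$. Otherwise $\opt(A')\ge\opt(A)/2$, and one of the eight sets $X$ has $\opt(X)\ge\opt(A)/16$. For large $n$, the term $O(\opt(A)/\log n)$ is negligible, and we obtain $\Omega(\opt(A)/\sqrt{\log\log n})$.
\end{proof}

\section{An Approximation Algorithm for Tree Instances}\label{sec:tree}

In this section we prove Theorem~\ref{thm:tree}. First attach a path of $D$ \emph{new} nodes above the root. Write $a\preceq v$ if $a$ equals $v$ or is an ancestor of $v$. In that case, $\delta(a,v)\ge1$ denotes the number of nodes on the path from $a$ to $v$. The lowest common ancestor of $v$ and $v'$ is $v\wedge v'$. With $\Lambda=\lceil1+\ln(2D)\rceil$, every node $v$ satisfies
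\begin{equation}\label{eq:harm}
\sum_{a\preceq v}\frac1{\delta(a,v)}\le\Lambda .
\end{equation}

\subsection{Plans and Their Rounding}

\begin{definition}
A \emph{plan} consists of numbers $y(a,v)\ge0$ for $a\preceq v$ and $x(a,j)\ge0$, where $x(a,j)=0$ unless $a\preceq a_j$, such that
\begin{align}
y(a,c)+\sum_{j:\,c\in I_j}x(a,j)&\le y(a,v)&&\text{for all $a\preceq v$ and all children $c$ of $v$,}\label{eq:P1}\\
\sum_{a\preceq v}y(a,v)&\le1&&\text{for all nodes $v$,}\label{eq:P2}\\
\sum_a\sum_{j\in B}x(a,j)&\le1&&\text{for all bags $B$.}\label{eq:P3}
\end{align}
Its \emph{value} is $\val(x)=\sum_{a,j}w_jx(a,j)$. The \emph{collision number} of a pair $(a,j)$ with $x(a,j)>0$ is
\[
\sum_{i\in B(j):\ x(a,i)>0}\frac{x(a,i)}{y(a,v_i\wedge v_j)} .
\]
\end{definition}

By \eqref{eq:P1}, $y(a,\cdot)$ does not increase along downward paths, and $x(a,j)\le y(a,v_j)$. In particular, the denominators are positive.

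Every solution gives a plan of the same value. Consider the connected components of the forest induced by the union of its stems. Let $y(a,v)=1$ if $v$ lies in a component with top node $a$, and let $x(a,j)=1$ if $j$ is selected and its stem lies in that component. All other entries are zero. Then \eqref{eq:P1} holds because there are no clashes. This plan also satisfies
\begin{equation}\label{eq:P4}
\mu_B(a,v):=\sum_{j\in B:\ v\preceq v_j}x(a,j)\ \le\ y(a,v)\qquad\text{for all bags $B$ and all $a\preceq v$.}
\end{equation}

Conversely, a plan can be rounded if its collision numbers are small.

\begin{lemma}\label{lem:round}
Given a plan whose collision numbers are at most $\gamma$, where $\gamma\ge1$, we can find in polynomial time a solution of expected profit at least $\val(x)/(256\gamma)$.
\end{lemma}
\begin{proof}
Let $\theta=1/(8\gamma)$. Independently for every node $a$, we grow a random subtree $Z_a$ and \emph{draw} some pairs $(a,j)$. With probability $y(a,a)/8$ we put $a$ into $Z_a$, and otherwise $Z_a$ stays empty. Whenever a node $v$ enters $Z_a$, we perform two steps.
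\begin{enumerate}
\item Draw each pair $(a,j)$ with $v_j=v$ independently with probability $\theta x(a,j)/y(a,v)$.
\item For a child $c$ of $v$, let $q_c=y(a,c)/y(a,v)$. Let $\pi_c$ be the probability that Step~1 draws no pair $(a,j)$ with $c\in I_j$. Toss an independent coin with success probability $q_c/\pi_c$. Put $c$ into $Z_a$ if the coin succeeds and no such pair was drawn.
\end{enumerate}
By \eqref{eq:P1} we have $\pi_c\ge1-\theta(1-q_c)\ge\max\{q_c,\frac12\}$. So the coin is well defined, and $c$ enters with conditional probability exactly $q_c$. Thus $\Pr[v\in Z_a]=y(a,v)/8$, and $(a,j)$ is drawn with probability $\theta x(a,j)/8$.

We claim that for $i\ne j$ with $x(a,i),x(a,j)>0$ and $v=v_i\wedge v_j$,
\begin{equation}\label{eq:pair}
\Pr[(a,i)\text{ is drawn}\mid(a,j)\text{ is drawn}]\le2\theta\,x(a,i)/y(a,v).
\end{equation}
Condition on $v\in Z_a$. Let $E_i$ be the event that $(a,i)$ is drawn if $v_i=v$, and otherwise the event that the child of $v$ towards $v_i$ enters $Z_a$. Define $E_j$ likewise. The event $E_i$ requires the success of one coin, whose success probability is at most $2\Pr[E_i]$. This success does not make $E_j$ more likely. Hence $\Pr[E_i\cap E_j]\le2\Pr[E_i]\Pr[E_j]$. All further choices on the way to $i$ and to $j$ are made in different subtrees and are independent. This proves \eqref{eq:pair}.

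We discard a drawn pair $(a,j)$ in each of the following cases.
\begin{itemize}
\item[(a)] Some $Z_{a'}$ with $a'\ne a$ contains $a$ or the parent of $a$.
\item[(b)] For another drawn pair $(a,i)$, the base $I_i$ contains the first node of $I_j$.
\item[(c)] For another drawn pair $(a',i)$, with any $a'$, the task $i$ lies in $B(j)$.
\end{itemize}
Given that $(a,j)$ is drawn, (a) has probability at most $\frac14$ by \eqref{eq:P2}, and (b) has probability at most $\theta$ by \eqref{eq:P1}. By \eqref{eq:P3} and \eqref{eq:pair}, (c) has probability at most $\theta/8+2\theta\gamma$. The sum is less than $\frac34$. So the tasks of the remaining pairs have expected profit at least $\theta\val(x)/32$.

By (c) they lie in distinct bags. Consider two remaining pairs $(a,i)$ and $(a',j)$, and suppose that some node $c\in I_i$ lies in $I_j\cup Q_j$. Note that $Q_i\subseteq Z_a$ and $Q_j\subseteq Z_{a'}$. If $a=a'$, then $c\notin I_j$ by (b), and $c\notin Z_a$ by Step~2, a contradiction. Let $a\ne a'$. If $c=a'$, then $Z_a$ contains the parent $v_i$ of $a'$. Otherwise $v_i\in Z_a\cap Z_{a'}$, so one of these subtrees contains the top node of the other. Both cases are excluded by (a).
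\end{proof}

\subsection{Two Plans with Small Collision Numbers}

By linear programming, compute a plan $(x,y)$ of maximum value among those that satisfy \eqref{eq:P4} and vanish whenever $a$ is a new node. Its value is at least the optimum. For $a\preceq v$ and $\mu_B(a,a)>0$, let
\[
\lambda_B(a,v)=\sum_{a\preceq v'\preceq v}\frac{\mu_B(a,v')}{\mu_B(a,a)} .
\]
If a task of $B$ is chosen with probability proportional to $x(a,\cdot)$, then $\lambda_B(a,v)$ is the expected number of nodes that the path from $a$ to this task shares with the path from $a$ to $v$. It lies between $1$ and $\delta(a,v)$, and it does not decrease as $v$ moves down.

For a pair with $x(a,j)>0$, put $\lambda(a,j)=\lambda_{B(j)}(a,v_j)$. Let $h=\lceil\sqrt\Lambda\,\rceil$. The pair is \emph{concentrated} if $\lambda(a,j)\ge2^{-h-1}\delta(a,v_j)$, and \emph{dispersed} otherwise. Write $\val(x)=V_{\rm con}+V_{\rm dis}$ for the contributions of the two kinds of pairs.

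For concentrated pairs it suffices to add to $y$ a small multiple of its running average.

\begin{lemma}\label{lem:con}
In polynomial time we can find a plan of value $V_{\rm con}/2$ whose collision numbers are $O(\sqrt\Lambda)$.
\end{lemma}
\begin{proof}
Let $\hat x=x/2$ on the concentrated pairs and $\hat x=0$ elsewhere. Let
\[
\bar y(a,v)=\frac1{\delta(a,v)}\sum_{a\preceq v'\preceq v}y(a,v'),\qquad \hat y=\frac12\Big(y+\frac{\bar y}\Lambda\Big).
\]
Like $y$, the average $\bar y$ does not increase along downward paths. So $(\hat x,\hat y)$ satisfies \eqref{eq:P1}, and clearly \eqref{eq:P3}. It satisfies \eqref{eq:P2} because, by \eqref{eq:harm},
\[
\sum_{a\preceq v}\bar y(a,v)\le\sum_{v'\preceq v}\frac1{\delta(v',v)}\sum_{a\preceq v'}y(a,v')\le\Lambda .
\]

Let $(a,j)$ be concentrated, and let $a=c_1,\dots,c_t=v_j$ be the path from $a$ to $v_j$. Put $\mu_k=\mu_{B(j)}(a,c_k)$, $\mu_{t+1}=0$ and $\eta=2^{-h-1}\mu_1/\Lambda$. By \eqref{eq:P4},
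\[
\bar y(a,c_k)\ge\bar y(a,c_t)\ge\frac{\mu_1+\dots+\mu_t}{t}=\frac{\lambda(a,j)\,\mu_1}{t}\ge\Lambda\eta ,
\]
and so $2\hat y(a,c_k)\ge\mu_k+\eta$. The tasks $i\in B(j)$ with $v_i\wedge v_j=c_k$ have total $x(a,\cdot)$-value $\mu_k-\mu_{k+1}$. Hence the collision number of $(a,j)$ is at most
\[
\sum_{k=1}^t\frac{\mu_k-\mu_{k+1}}{\mu_k+\eta}\le\int_0^{\mu_1}\frac{ds}{s+\eta}=\ln\big(1+2^{h+1}\Lambda\big)=O(\sqrt\Lambda).\qedhere
\]
\end{proof}

For dispersed pairs we use subtrees that start higher up. By \eqref{eq:harm}, there is room for a subtree from \emph{every} node $r$ that reaches each descendant $v$ with probability about $1/(\Lambda\delta(r,v))$. Once such a subtree has arrived at $a$, it typically continues for another $\delta(r,a)$ steps. If the tasks of a bag have separated by then, they rarely collide.

\begin{lemma}\label{lem:dis}
In polynomial time we can find a plan of value $\Omega(V_{\rm dis}/\sqrt\Lambda)$ whose collision numbers are at most $2$.
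\end{lemma}
\begin{proof}
We say that a pair $(a,j)$ with $x(a,j)>0$ is \emph{lent} to a node $r\preceq a$ if
\[
\lambda(a,j)\le\delta(r,a)\le\delta(a,v_j).
\]
Define
\[
\tilde x(r,j)=\sum_{a:\ (a,j)\text{ is lent to }r}\frac{x(a,j)}{\delta(r,a)} .
\]
For a root-leaf path $\Pi$ through a node $v$, let $J(\Pi,v)$ be the set of tasks whose base contains a node of $\Pi$ strictly below $v$. For $r\preceq v$, define
\[
\tilde y(r,v)=\frac1{\delta(r,v)}+\max_{\Pi\ni v}\ \sum_{j\in J(\Pi,v)}\tilde x(r,j).
\]
We show that $(\hat x,\hat y)=(\tilde x,\tilde y)/(4\Lambda)$ has the required properties. Condition \eqref{eq:P1} is immediate from the definition of $\tilde y$, and \eqref{eq:P3} follows from \eqref{eq:harm}.

\smallskip\noindent\emph{Condition \eqref{eq:P2}.}
Summing \eqref{eq:P1} for $(x,y)$ along a root-leaf path $\Pi$ gives
\begin{equation}\label{eq:tele}
\sum_{j\in J(\Pi,v')}x(a,j)\le y(a,v')\qquad\text{for all $v'\in\Pi$ and $a\preceq v'$.}
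\end{equation}
Fix $r\preceq v$ and $\Pi\ni v$, and let $t=\delta(r,v)$. We bound the contributions of the nodes $a$ to $\sum_{j\in J(\Pi,v)}\tilde x(r,j)$. Only nodes on $\Pi$ contribute. A node $a\preceq v$ contributes at most $y(a,v)/\delta(r,a)$, by \eqref{eq:tele}. Group the other nodes by the integer $k\ge0$ with $2^kt<\delta(r,a)\le2^{k+1}t$. If $a$ is in group $k$ and $(a,j)$ is lent to $r$, then
\[
\delta(r,v_j)=\delta(r,a)+\delta(a,v_j)-1\ge2\delta(r,a)-1>2^{k+1}t .
\]
So the node $v'$ of $\Pi$ with $\delta(r,v')=2^{k+1}t$ satisfies $a\preceq v'$ and $j\in J(\Pi,v')$, for all contributing pairs of the group. By \eqref{eq:tele} and \eqref{eq:P2}, the group contributes at most $1/(2^kt)$. Altogether,
\[
\tilde y(r,v)\le\frac3{\delta(r,v)}+\sum_{r\preceq a\preceq v}\frac{y(a,v)}{\delta(r,a)} .
\]
By \eqref{eq:harm} and \eqref{eq:P2}, the sum over all $r\preceq v$ is at most $3\Lambda+\Lambda$.

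\smallskip\noindent\emph{Value.}
Let $(a,j)$ be dispersed. Because of the new nodes, every integer between $\lambda(a,j)$ and $\delta(a,v_j)\le D$ equals $\delta(r,a)$ for some $r$. The reciprocals of these integers sum to at least
\[
\ln\frac{\delta(a,v_j)}{2\lambda(a,j)}\ge h\ln2 .
\]
Hence $\val(\hat x)\ge V_{\rm dis}\cdot h\ln 2/(4\Lambda)$.

\smallskip\noindent\emph{Collision numbers.}
Let $\hat x(r,j)>0$ and $B=B(j)$. Let $B_a$ be the set of tasks $i\in B$ such that $(a,i)$ is lent to $r$. As $\tilde y(r,v)\ge1/\delta(r,v)$, the collision number of $(r,j)$ is at most
\begin{equation}\label{eq:coll}
\sum_a\sum_{i\in B_a}x(a,i)\,\frac{\delta(r,v_i\wedge v_j)}{\delta(r,a)} .
\end{equation}
Fix $a$ with $B_a\neq\emptyset$. If $a\not\preceq v_j$, then $v_i\wedge v_j\preceq a$ for all $i\in B_a$, and the inner sum is at most $\mu_B(a,a)$. Otherwise $\delta(r,v_i\wedge v_j)\le\delta(r,a)+\delta(a,v_i\wedge v_j)$. Choose $i^*\in B_a$ such that $v^*=v_{i^*}\wedge v_j$ is lowest. Then
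\[
\sum_{i\in B_a}x(a,i)\,\delta(a,v_i\wedge v_j)\le\sum_{a\preceq v\preceq v^*}\mu_B(a,v)\le\lambda(a,i^*)\,\mu_B(a,a)\le\delta(r,a)\,\mu_B(a,a).
\]
So the inner sum in \eqref{eq:coll} is always at most $2\mu_B(a,a)$. By \eqref{eq:P3}, the total is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Round the plans of Lemmas~\ref{lem:con} and~\ref{lem:dis} with Lemma~\ref{lem:round}. The expected profits are $\Omega(V_{\rm con}/\sqrt\Lambda)$ and $\Omega(V_{\rm dis}/\sqrt\Lambda)$. Since $V_{\rm con}+V_{\rm dis}$ is at least the optimum, the better solution is an $O(\sqrt{\log D})$-approximation.
\end{proof}

\section{Main Approximation Algorithm}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Apply Theorem~\ref{thm:small} to the small tasks and Theorem~\ref{thm:large} to the large tasks. By Theorem~\ref{thm:BSW}, the second set is feasible, and restricting the large tasks to admissible sets loses a factor of at most $16$. So the more profitable of the two sets is an $O(\sqrt{\log\log n})$-approximation.
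\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

We reduce from 3SAT. Theorem~\ref{thm:hard} will follow from the next statement.

\begin{theorem}\label{thm:gap}
Given a formula of size $N$ and an integer $H\ge2$, one can compute in time $N^{\exp(O(H^2\log H))}$ a spanUFP instance, with all numbers in unary, and a number $V>0$, such that the following holds. The optimum is at least $HV/2$ if the formula is satisfiable, and at most $104\,V$ otherwise.
\end{theorem}

We first build a covering problem with $H$ stages. We then arrange many copies of it in a tree, and finally we embed the tree into a path.

\subsection{A Covering Problem with $H$ Stages}

The only external result we need is the hardness of label cover~\cite{ALMSS,Raz}; see~\cite{Fei} for the regular form. For $0<\rho<1/2$, a formula of size $N$ can be transformed in time $N^{O(\log(1/\rho))}$ into a biregular bipartite graph with sides $X$ and $Y$, alphabets $\Sigma$ and $\Sigma'$ of size $\rho^{-O(1)}$, and a map $\pi_{xy}:\Sigma\to\Sigma'$ for each edge $xy$. A labeling of $X$ by $\Sigma$ and of $Y$ by $\Sigma'$ \emph{satisfies} $xy$ if $\pi_{xy}$ maps the label of $x$ to that of $y$. If the formula is satisfiable, then some labeling satisfies all edges. Otherwise, none satisfies more than a $\rho$ fraction of them.

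For a family $\cA$ of subsets of a universe $U$, let $\cov(\cA)$ be the fraction of $U$ that it covers. Families are indexed, so they may contain equal sets.

\begin{lemma}\label{lem:sets}
In time $N^{H^{O(1)}}$ one can compute integers $k$ and $R$ with $4H<R\le H^{O(1)}$, a universe $U$, and a family $\cS$ of $Rk$ sets of size $|U|/k$ each. The sets are colored with $H^{O(1)}$ colors, and sets of equal color are disjoint. Moreover:
\begin{itemize}
\item[(i)] If the formula is satisfiable, then some $k$ sets of $\cS$ partition $U$.
\item[(ii)] Otherwise, $\cov(\cA)\le1-e^{-|\cA|/k}+H^{-2}$ for all $\cA\subseteq\cS$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\epsilon=H^{-2}$, $q=3/\epsilon$, $p=3q/\epsilon^2$ and $\rho=\epsilon/(3q^2p^2)$. Take the label cover instance for $\rho$. Let $R=|\Sigma|$, where $R>4H$ can be ensured by duplicating labels, and let $k=q|X|$. The elements of $U$ are the tuples $(y,x_1,\dots,x_q,f)$, where $y\in Y$, each $x_i$ is a neighbor of $y$, and $f:\Sigma'\to\{1,\dots,q\}$. For $1\le i\le q$, $x\in X$ and $\sigma\in\Sigma$, the set $S(i,x,\sigma)$ consists of the tuples with $x_i=x$ and $f(\pi_{xy}(\sigma))=i$. By biregularity it has size $|U|/k$. Its color is $(i,\sigma)$.

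For (i), take a labeling that satisfies all edges, and choose the $k$ sets $S(i,x,\sigma)$ in which $\sigma$ is the label of $x$. A tuple lies in exactly one of them, namely the one in which $i$ is the image under $f$ of the label of $y$, and $x=x_i$.

For (ii), let $s=|\cA|/k$. We may assume that $s<1/\epsilon$, since otherwise the bound exceeds one. Define the lists $\Sigma_i(x)=\{\sigma:S(i,x,\sigma)\in\cA\}$. For a uniformly random tuple $(y,x_1,\dots,x_q)$, let $t=\sum_i|\Sigma_i(x_i)|$. Then $\E[t]=qs$, and $\Pr[t>p]\le\epsilon/3$.

Fix $i\ne i'$. Let $\beta$ be the probability that $t\le p$ and that $\pi_{x_iy}(\Sigma_i(x_i))$ meets $\pi_{x_{i'}y}(\Sigma_{i'}(x_{i'}))$. Label every $x\in X$ by a random member of $\Sigma_i(x)$. For every $y\in Y$, pick a random neighbor $x'$ and label $y$ by the image under $\pi_{x'y}$ of a random member of $\Sigma_{i'}(x')$. (Empty lists give arbitrary labels.) In expectation this satisfies at least a $\beta/p^2$ fraction of the edges. So $\beta\le p^2\rho=\epsilon/(3q^2)$.

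Hence, with probability at least $1-2\epsilon/3$, the $q$ projected lists are pairwise disjoint. In that case a random $f$ leaves the tuple uncovered with probability at least $(1-1/q)^t$. By convexity,
\[
1-\cov(\cA)\ge\Big(1-\frac1q\Big)^{qs}-\frac{2\epsilon}3\ge e^{-s-s/q}-\frac{2\epsilon}3\ge e^{-s}-\frac1q-\frac{2\epsilon}3=e^{-s}-\epsilon .\qedhere
\]
\end{proof}

We now iterate this set system $H$ times. An \emph{address} is a sequence of fewer than $H$ colors, and a \emph{table} is a map $g$ from the addresses to $U$. Let $\chi(S_1,\dots,S_h)$ be the sequence of colors of the sets $S_1,\dots,S_h$. A \emph{word} $(S_1,\dots,S_H)\in\cS^H$ \emph{serves} the table $g$ if
\begin{equation}\label{eq:serve}
g(\chi(S_1,\dots,S_{h-1}))\in S_h\qquad\text{for }h=1,\dots,H.
\end{equation}
These conditions concern distinct addresses. So every word serves exactly a $k^{-H}$ fraction of the tables. Let $M$ be the number of tables served by one word.

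If the formula is satisfiable, call the $k$ sets of Lemma~\ref{lem:sets}(i) \emph{planted}. Then every table is served by exactly one word that consists of planted sets. These words have $k^h$ prefixes of length $h$. In the unsatisfiable case, words with that few prefixes serve only an $O(1/H)$ fraction of the tables.

\begin{lemma}\label{lem:tables}
Suppose that the formula is unsatisfiable. Let $\mathcal W$ be a set of words that have $n_h$ distinct prefixes of length $h$. Then the fraction of tables served by a word of $\mathcal W$ is at most
\[
\frac6{H^2}\sum_{h=1}^H\frac{n_h}{k^h}.
\]
\end{lemma}
\begin{proof}
Let $g$ be a uniformly random table. For a sequence $\omega$ of $h\le H$ sets, let $E_\omega$ be the event that some word of $\mathcal W$ with prefix $\omega$ satisfies the conditions \eqref{eq:serve} with index greater than $h$. Let $p(\omega)=\Pr[E_\omega]$. The event depends only on the entries of $g$ whose address begins with $\chi(\omega)$.

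Let $h<H$, and condition on the element $g(\chi(\omega))$. The sets $S$ that contain it have distinct colors. So the events $E_{\omega S}$ for these sets are independent, and unaffected by the conditioning. It follows that $p(\omega)=\E[\cov(\cA)]$, where $\cA$ contains each $S\in\cS$ independently with probability $p(\omega S)$.

For $\theta,s\ge0$ we have $(1+\theta)(1-e^{-s})-s\le\theta-\ln(1+\theta)\le\theta^2/2$. Applying this and Lemma~\ref{lem:sets}(ii) to $\cA$, and taking expectations, gives
\begin{equation}\label{eq:rec}
(1+\theta)\,p(\omega)\le\frac1k\sum_{S\in\cS}p(\omega S)+\frac{\theta^2}2+\frac{1+\theta}{H^2}.
\end{equation}
Let $p_h=k^{-h}\sum_{|\omega|=h}p(\omega)$. Only prefixes of $\mathcal W$ contribute to this sum. For $1\le h<H$, put $i=H-h$ and $1+\theta=(i+1)^2/i^2$, so that $i\theta\le3$. Sum \eqref{eq:rec} over the $n_h$ prefixes of length $h$, and multiply by $i^2k^{-h}$. This yields
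\[
(H-h+1)^2\,p_h\le(H-h)^2\,p_{h+1}+\Big(\frac92+1\Big)\frac{n_h}{k^h}.
\]
Since $p_H=n_H/k^H$, adding these inequalities gives $H^2p_1\le6\sum_hn_h/k^h$. Finally, the fraction of served tables is $p_0$, and $p_0\le p_1$ by the union bound.
\end{proof}

\subsection{Arranging the Copies in a Tree}

For $1\le c\le H$ and $1\le h\le H$, define
\[
L_{c,h}=H\,R^{(c-1)H+h},\qquad \Delta_c=4H^3R^{(c-1)H},\qquad T=\Delta_{H+1}=4H^3R^{H^2}.
\]
The numbers $L_{c,h}$ are distinct and form a geometric progression with ratio $R$. Moreover,
\begin{equation}\label{eq:scales}
\Delta_cR^h=4H^2L_{c,h}\qquad\text{and}\qquad\Delta_{c+1}=\Delta_cR^H .
\end{equation}

The copies of the covering problem are called \emph{rounds}. For each \emph{class} $c\in\{1,\dots,H\}$ there are $T/\Delta_c$ rounds, with \emph{start times} $a=c+i\Delta_c$ for $0\le i<T/\Delta_c$. A round owns $H+1$ \emph{coordinates}, which are placed at the times
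\[
t_1=a\qquad\text{and}\qquad t_{h+1}=a+L_{c,h}\quad(h=1,\dots,H).
\]
The first $H$ coordinates range over $\cS$, and together they form a word. The last one ranges over $\{1,\dots,M\}$, and selects one of the $M$ tables served by this word. We call $t_{H+1}$ the \emph{end time} of the round. It is congruent to $c$ modulo $H$, so distinct rounds have distinct end times. The largest end time $D$ is at most $T+L_{H,H}$, and hence $D+1\le2T$.

The tree has depth $D$. A node of depth $t$ is an assignment of values to all coordinates with time at most $t$, and its ancestors are its restrictions. The \emph{tasks} of a round are the nodes whose depth is its end time. The \emph{foreign} coordinates of a round are the coordinates of other rounds whose time is at most its end time. Two tasks of a round lie in the same bag if they agree on the foreign coordinates and select the same table. A set of tasks is \emph{valid} if it contains at most one task of each bag, and if
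\begin{equation}\label{eq:valid}
\text{no selected task of a round with start time $a$ has a selected proper ancestor of depth $\ge a$.}
\end{equation}

Each round of class $c$ has a total profit of $\Delta_c$, which is divided equally among its bags. A task has the profit of its bag. Thus every class has total profit $T$. A round has one bag for every choice of the foreign coordinates and of a table. (This includes empty bags, for tables served by no word.) There are $Mk^H$ tables, and $(Rk)^HM$ values of the round's own coordinates. So the round has $R^H$ times as many tasks as bags. Let $\Pi$ be a uniformly random root-leaf path, so that all its coordinates are independent and uniform. By \eqref{eq:scales}, a task $v$ of class $c$ has profit
\begin{equation}\label{eq:profit}
\Delta_{c+1}\cdot\Pr[v\in\Pi].
\end{equation}

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then some valid set has profit at least $HT/2$.
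\end{lemma}
\begin{proof}
Every bag contains exactly one task whose word consists of planted sets. Call it the \emph{candidate} of the bag. A round is \emph{alive} at a node $v$ of depth $t$ if its times satisfy $t_1\le t<t_{H+1}$, and $v$ assigns planted sets to all its coordinates with time at most $t$. Select the candidates at which no round is alive. This set is valid, because the round of a candidate is alive at all its proper ancestors of depth at least the start time.

Fix a round with end time $t$, and pick one of its bags uniformly at random. The foreign coordinates of its candidate are independent and uniform. So another round with $t_h\le t<t_{h+1}$ is alive there with probability $R^{-h}$. For given $c$ and $h$, there are at most $L_{c,h}/\Delta_c+1$ such rounds in class $c$. By \eqref{eq:scales} and $R>4H$, the candidate is rejected with probability at most
\[
\sum_{c=1}^H\sum_{h=1}^H\Big(\frac{R^h}{4H^2}+1\Big)R^{-h}\le\frac14+\frac H{R-1}\le\frac12 .
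\]
So we collect at least half of the profit of every round.
\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable, then every valid set has profit at most $104\,T$.
\end{lemma}
\begin{proof}
Fix a valid set. The \emph{marks} of the random path $\Pi$ are $0$, $D+1$, and the depths of the selected nodes on $\Pi$. Two consecutive marks $z<z'$ form a \emph{gap} of length $G=z'-z$. The gap lengths sum to $D+1\le2T$. We will bound the profit by the expected sum of certain charges to the gaps, where a gap of length $G$ is charged at most $52G$.

A round with start time $a$ \emph{belongs} to the gap with $z<a\le z'$, and its \emph{age} is $a-z$. A round of class $c$ is \emph{young} if its age is at most $\Delta_c$, \emph{old} if its age exceeds $\Delta_{c+1}$, and \emph{mature} otherwise. The age depends only on coordinates with time less than $a$, and all of these are foreign to the round. So each bag of the round, and each of its tasks, is young, mature or old. We treat the three kinds separately.

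\smallskip\noindent\emph{Case 1: Old tasks.}
By \eqref{eq:profit}, it suffices to charge $\Delta_{c+1}$ whenever $\Pi$ passes through a selected old task of class $c$. We charge the gap that ends at this task. By \eqref{eq:valid}, the round of the task belongs to this gap, so $G>\Delta_{c+1}$. Each gap is charged at most once, and thus at most $G$.

\smallskip\noindent\emph{Case 2: Mature tasks.}
The mature bags of a round of class $c$ have total profit $\Delta_c\cdot\Pr[\text{the round is mature}]$. So we let every mature round charge $\Delta_c$ to its gap. A gap has no mature round of class $c$ if $G\le\Delta_c$, and otherwise it has at most $\min\{G,\Delta_{c+1}\}/\Delta_c$ of them. The largest class with $\Delta_c<G$ therefore charges at most $G$. The smaller classes together charge at most $2G$, since the $\Delta_c$ grow geometrically. The total is at most $3G$.

\smallskip\noindent\emph{Case 3: Young tasks.}
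Consider a round of class $c$ with start time $a$, and fix values of its foreign coordinates for which it is young. Let $\mathcal W$ be the set of words of its selected tasks with these values, and let $n_h$ be the number of their prefixes of length $h$. The fixed values and a prefix of length $h$ determine the path at all depths less than $a+L_{c,h}$. For a prefix of $\mathcal W$, this path has no mark in $[a,a+L_{c,h})$, by \eqref{eq:valid}. Hence, conditioned on the fixed values,
\[
\frac{n_h}{(Rk)^h}\le\Pr\big[\Pi\text{ has no mark in }[a,a+L_{c,h})\big].
\]
The bags with the fixed values correspond to the tables, and a bag contains a selected task only if its table is served by $\mathcal W$. Apply Lemma~\ref{lem:tables} and average over the foreign coordinates. The profit of the selected young tasks of the round is then at most
\[
\sum_{h=1}^H\frac{6\Delta_cR^h}{H^2}\,\Pr\big[\text{the round is young, and $\Pi$ has no mark in }[a,a+L_{c,h})\big].
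\]
By \eqref{eq:scales}, the coefficient equals $24L_{c,h}$. The event implies that the gap of the round has length $G\ge L_{c,h}$. So we let a young round charge $24L_{c,h}$ to its gap, for every $h$ with $L_{c,h}\le G$. A gap has at most one young round of each class. The numbers $L_{c,h}$ that are at most $G$ sum to at most $2G$. So the gap is charged at most $48G$.

\smallskip
Altogether the profit is at most $(1+3+48)\cdot2T$.
\end{proof}

\subsection{Embedding the Tree into a Path}

It remains to express validity by capacities. Bags are enforced by making longer jobs slightly less demanding, so that a job fits only into the places meant for it.

\begin{lemma}\label{lem:embed}
Let the tree have $Z$ nodes. There is a spanUFP instance with one job for each non-empty bag, whose feasible solutions correspond to the valid sets and have the same profit. The number of edges, the demands and the capacities are at most $(4Z)^{D+2}$.
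\end{lemma}
\begin{proof}
Let $Q=4Z$. Give each node a \emph{type} in $\{1,\dots,Z\}$, such that two nodes have the same type exactly if they are tasks of one bag. For a node $v$ of depth $t$ and type $\kappa$, let $a(v)\le t$ be the start time of its round, or $a(v)=t$ if $v$ is not a task. Define
\[
p(v)=Q^{D+1-t}+\kappa,\qquad d(v)=(Z+1-\kappa)\,Q^t,\qquad u(v)=d(v)+Q^{a(v)}-1 .
\]
Each node $v$ receives a subpath $X_v$ with $p(v)$ edges, and the root receives the whole path. The subpaths of the children of $v$ are placed inside $X_v$, with at least one edge before, between and after them. They fit, because $Z(Q^{D-t}+Z+1)\le Q^{D+1-t}$ for $t<D$. The other edges of $X_v$ are the \emph{own} edges of $v$, and have capacity $u(v)$. The job of a bag has the profit of the bag, length $p(v)$ and demand $d(v)$, where $v$ is any task of the bag.

Consider a feasible placement of a job of depth $t$ and type $\kappa$. Own edges of nodes of smaller depth have capacity less than $Q^t$, which is too small. So the job lies inside $X_v$ for one node $v$ of depth $t$. By its length, the type of $v$ is at least $\kappa$. The job is longer than the subpath of any child, so it uses an own edge of $v$. As $u(v)<d(v)+Q^t$, the type of $v$ is at most $\kappa$. Hence $v$ is a task of the job's bag, and the job occupies exactly $X_v$.

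So a solution corresponds to a set of tasks with at most one from each bag. An own edge of $v$ is used by the selected nodes among $v$ and its ancestors. For every $a$, those of depth less than $a$ have total demand at most $Z(1+Q+\dots+Q^{a-1})\le Q^a-1$, whereas a single one of depth at least $a$ has demand at least $Q^a$. Therefore the capacity $u(v)$ is respected if $v$ is not selected. If $v$ is selected, then it is respected exactly if no proper ancestor of depth at least $a(v)$ is selected. This is \eqref{eq:valid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Multiply all profits by the number of leaves. By \eqref{eq:profit}, they become integers that are at most $TZ$. Let $V$ be $T$ times the number of leaves. The bounds on the optimum follow from Lemmas~\ref{lem:yes}, \ref{lem:no} and~\ref{lem:embed}.

For the size, note that $D<2T=\exp(O(H^2\log H))$. There are $\exp(O(H\log H))$ addresses, so every coordinate has at most $N^{\exp(O(H\log H))}$ values. There are at most $(H+1)D$ coordinates. Hence both $Z$ and $(4Z)^{D+2}$ are bounded by $N^{\exp(O(H^2\log H))}$. The construction takes time polynomial in these numbers.
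\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Theorem~\ref{thm:gap}, an algorithm with ratio less than $H/208$ decides satisfiability. For constant $H$ the reduction takes polynomial time, which proves (i).

For (ii), let $H=\lfloor c_0\sqrt{\log\log N/\log\log\log N}\rfloor$ with a small constant $c_0>0$. For large $N$, the reduction takes time at most $N^{\log N}$, and the instance has $n\le N^{\log N}$ tasks. Then $\log\log n=O(\log\log N)$, and so $H=\Omega(\sqrt{\log\log n/\log\log\log n})$. A running time that is quasi-polynomial in the size of the instance is quasi-polynomial in $N$.
\end{proof}

In a spanUFP instance, all tasks of a bag have the same profit. So the bag constraints can be dropped if the objective counts each bag only once. This objective is a weighted coverage function.

\begin{corollary}\label{cor:sub}
Both lower bounds of Theorem~\ref{thm:hard} hold for UFPP without bags and with a monotone submodular objective, even if it is an explicitly given weighted coverage function.
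\end{corollary}

\section{Discussion}\label{sec:discussion}

We have shown that the constant factor approximation for UFPP does not extend to jobs that can be moved in time, and that the true ratio is $(\log\log n)^{1/2\pm o(1)}$. Unless $NP$ has quasi-polynomial time algorithms, the resource augmentation in~\cite{AGHTW} is thus needed to obtain any constant ratio.

A factor $O(\sqrt{\log\log\log n})$ separates our two bounds. It comes from Lemma~\ref{lem:sets}, in which only a $1/H^{O(1)}$ fraction of the sets is planted. Because of this, consecutive scales in the reduction differ by a factor $H^{O(1)}$ rather than by a constant. We do not know which bound is closer to the truth.

Two further questions remain. One is to derandomize the algorithm. The other is whether the ratio $O(\sqrt{\log\log n})$ can be achieved for every monotone submodular objective. Our linear program for trees uses the bags explicitly, so this seems to require a different relaxation.

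\end{document}
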